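\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\Ws}{\mathcal{W}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\He}{H_\varepsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Asymptotic Optimality of Linear Gaussian Mechanisms for Private Counting on Long Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the release of all running sums of a stream of $n$ bits under $(\eps,\delta)$-differential privacy, with mean squared error as the cost. The best known mechanisms are linear and add correlated Gaussian noise. We show that for fixed $\eps$ and $\delta>0$ no mechanism of any kind improves on them, even in the leading constant. The optimal cost is $(u_*+o(1))(\ln n/\pi)^2$ with $u_*$ explicit. In the usual range of parameters $u_*$ is the variance of the exactly calibrated scalar Gaussian mechanism; in general one must allow the variance to be random. We obtain the corresponding constant for all bounded vector-valued streams. The proof rests on a central limit theorem for arbitrary noise viewed in a random step direction. We also determine the order of the optimal cost uniformly in small $\delta$. Under pure differential privacy it is $\eps^{-2}\ln^3 n$, so the binary tree mechanism is optimal up to a constant factor.
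\end{abstract}

\section{Introduction}
Adding Gaussian noise to a linear function of the data is the standard way to obtain approximate differential privacy. It is convenient because privacy and accuracy then both depend on a covariance matrix alone. It need not be optimal. For a single count, truncated Laplace noise is more accurate at the same level of privacy~\cite{geng}.

This paper asks what is optimal for \emph{continual counting}, where all $n$ running sums of a stream of bits must be released. The problem was introduced by Dwork, Naor, Pitassi and Rothblum~\cite{dnpr} and by Chan, Shi and Song~\cite{css}, and its vector version underlies a widely used method of private learning~\cite{kairouz}. The binary tree mechanism of~\cite{dnpr,css} has mean squared error $O(\eps^{-2}\ln^3n)$ with $\delta=0$. For $\delta>0$, the square root factorization~\cite{fhu,huu} attains
\begin{equation}
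(1+o(1))\,\sigma^2(\eps,\delta)\,(\ln n/\pi)^2, \label{eq:known}
\end{equation}
where $\sigma^2(\eps,\delta)$ is the Gaussian variance needed to protect one count. Henzinger, Upadhyay and Upadhyay~\cite{huu} showed that \eqref{eq:known} is optimal \emph{among Gaussian factorization mechanisms}. For arbitrary mechanisms they proved a lower bound of order $\ln^2n$, with a constant that does not grow as $\delta\to0$. The general optimality theorems of~\cite{enu,nt} likewise lose factors that depend on the privacy parameters.

Two questions are thus left open. Can a nonlinear or non-Gaussian mechanism beat \eqref{eq:known}? And where between $\ln^2n$ and $\ln^3n$ does the optimal error lie when $\delta$ is very small or zero? See~\cite{elders} for upper bounds in the latter regime. Bairaktari and Larsen~\cite{bl} recently proved tight lower bounds for a different cost, the expected largest error over time. A lower bound on the largest error does not give one on the mean squared error.

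Our approach comes from stochastic control. Kulkarni~\cite{kulkarni} showed that linear strategies are nearly optimal for most static teams with high-dimensional log-concave noise. The cost of a linear strategy depends only on second moments, which gives an upper bound. In a random direction the noise is nearly Gaussian by a theorem of Eldan and Klartag~\cite{ek}, although its coordinates are dependent. A one-sided comparison and a compactness argument then extend the Gaussian lower bound to all strategies.

We use the same plan. Here the random direction costs nothing: privacy must hold for every entry of the stream, so we may attack one chosen at random. The conclusion therefore concerns the given problem, not merely most problems. The theorem of~\cite{ek} itself does not apply, since the noise need not be log-concave and only $n$ directions are available. We prove a substitute.

\subsection{Contributions}
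We answer both questions. Theorem~\ref{thm:main} gives the exact leading constant for all fixed $\eps\ge0$ and $\delta\in(0,1)$, and for every bounded alphabet in $\R^d$. In particular, \eqref{eq:known} is optimal among all mechanisms whenever $\eps\le1$ and $\delta\le1/2$. Theorem~\ref{thm:order} shows that the optimal error has order
\[
\eps^{-2}\ln^2n\cdot\min\{\ln n,\ \ln(\eps/\delta)\}
\]
for $n^{-1/4}\le\eps\le1$ and all $\delta$ below a constant multiple of $\eps$, including $\delta=0$. Both lower bounds allow the mechanism to be biased, to use data-dependent noise and to see the whole stream in advance. To our knowledge both are new.

Central limit theorems have been used in privacy before. Dong, Roth and Su~\cite{drs} proved one for compositions of many mechanisms. Dong, Su and Zhang~\cite{dsz} proved one for certain log-concave noises shifted in a random direction, and noted the analogy with convex geometry. Wei, Bienstock and Polychroniadou~\cite{wbp} showed that Gaussian noise is asymptotically optimal for one high-dimensional query with Euclidean sensitivity. These works use independence, a special form of the density, or rotational symmetry. None of these is available for continual counting.

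\subsection{Organization}
Section~\ref{sec:def} defines the problem and reduces it to additive noise. Section~\ref{sec:clt} proves the central limit theorem. The main results are in Section~\ref{sec:main}, and Section~\ref{sec:conc} concludes. The more computational proofs are in the Appendix.

\section{Problem definition}\label{sec:def}

\subsection{Preliminaries}
We write $\norm{\cdot}$ for the Euclidean or Frobenius norm, $\varphi$ and $\Phi$ for the standard normal density and distribution function, and
\[
\Lambda_n:=(\ln n)/\pi .
\]
The \emph{step vectors} $v_1,\dots,v_N\in\R^N$ have $v_k(t)=1$ for $t\ge k$ and $v_k(t)=0$ for $t<k$.

A \emph{test} is a measurable function with values in $[0,1]$. For $\eps\ge0$ and random elements $Y,Y'$ of the same space, let
\[
\He(Y'\|Y):=\sup_{f\ \mathrm{test}}\big\{\E f(Y')-e^\eps\,\E f(Y)\big\}.
\]
This quantity is jointly convex in the two laws, and it does not increase when one map is applied to both arguments. On a compact metric space continuous tests suffice, by density in $L^1$. There $\He$ is therefore lower semicontinuous under weak convergence.

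If $G$ is a standard Gaussian vector and $\norm a\le1$, then $\He(\sqrt uG+a\|\sqrt uG)$ is at most
\[
g(u):=\Phi\Big(\frac1{2\sqrt u}-\eps\sqrt u\Big)-e^\eps\Phi\Big(-\frac1{2\sqrt u}-\eps\sqrt u\Big),
\]
with equality when $\norm a=1$~\cite{bw}. Put $g(0)=1$. Differentiation gives
\begin{equation}
g'(u)=-\tfrac12u^{-3/2}\varphi\Big(\frac1{2\sqrt u}-\eps\sqrt u\Big). \label{eq:gprime}
\end{equation}
Thus $g$ decreases continuously and strictly from $1$ to $0$. Allowing the variance to be a random variable $U$ leads to
\[
\bar g(u):=\inf\{\E g(U):\ U\ge0,\ \E U\le u\}.
\]
For $\delta\in(0,1)$ define
\[
\sigma^2(\eps,\delta):=g^{-1}(\delta),\qquad u_*(\eps,\delta):=\bar g^{-1}(\delta).
\]
The next lemma, proved in the Appendix, shows that $u_*$ is well defined and usually equals $\sigma^2$.

\begin{lemma}\label{lem:g}
The function $\bar g$ is a continuous decreasing bijection from $[0,\infty)$ to $(0,1]$. If $\delta\le1/2$ and $\sigma^2(\eps,\delta)\ge1/(2\pi)$, then $u_*=\sigma^2$. This holds whenever $\eps\le1$ and $\delta\le1/2$, and for every $\eps$ once $\delta$ is small enough.
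\end{lemma}

\subsection{Private running sums}
Fix a bounded alphabet $\Xs\subset\R^d$ with a symmetric relation $\sim$. Let $\Ws:=\{b-a:a\sim b\}$, and assume it contains a nonzero vector. A \emph{stream} is an $n\times d$ matrix $X$ with rows in $\Xs$. We write $X\sim X'$ if the two streams differ in one row and the two letters in that row are related. Let $A_n$ be the $n\times n$ lower triangular matrix of ones, so that $A_nX$ lists the running sums.

A \emph{mechanism} $M$ assigns to each stream a random $n\times d$ matrix. It is \emph{$(\eps,\delta)$-private} if
\[
\He(M(X')\|M(X))\le\delta\quad\mbox{for all }X\sim X'.
\]
This is the usual definition of differential privacy. The cost of $M$ is
\[
J(M):=\sup_X\frac1n\E\norm{M(X)-A_nX}^2 ,
\]
and $J_n^*(\eps,\delta)$ is the infimum of $J(M)$ over all $(\eps,\delta)$-private mechanisms. The alphabet will enter only through
\[
\gamma:=\inf\{\tr\Sigma:\ \Sigma\succ0,\ w^\top\Sigma^{-1}w\le1\ \ \forall w\in\Ws\}.
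\]

\begin{example}
Continual counting is the case $\Xs=\{0,1\}$ with $0\sim1$, and has $\gamma=1$. In private learning, $\Xs$ is the unit ball of $\R^d$ and every letter is related to $0$. Then $\gamma=d$.
\end{example}

The first step replaces a mechanism by noise that does not depend on the data. Reductions of this kind are standard~\cite{bdkt,enu}. We need a version that loses no constant factor.

\begin{lemma}\label{lem:reduce}
Let $M$ be $(\eps,\delta)$-private, let $w_1,\dots,w_r\in\Ws$, and let $N,m,p$ be positive integers with $N(rm+p)\le n$. There is a random $N\times d$ matrix $Z$ with $\E\norm Z^2\le nJ(M)/p$ and
\[
\He(Z+v_kw_i^\top\|Z)\le\delta+\frac1{m+1}\quad\mbox{for all }k,i.
\]
\end{lemma}
\begin{proof}
Write $w_i=b_i-a_i$ with $a_i\sim b_i$. For $s\in\{0,\dots,m\}^{N\times r}$, build a stream $X(s)$ from $N$ blocks. Each block has $r$ runs of length $m$, followed by $p$ copies of a fixed letter. Run $i$ of block $k$ consists of $s_{ki}$ copies of $b_i$ followed by $m-s_{ki}$ copies of $a_i$. Fill any remaining positions with the fixed letter.

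Let $\Pi$ be the $N\times n$ matrix that averages over the last $p$ positions of each block. Then
\[
F(s):=\Pi A_nX(s)=F(0)+\sum_{k,i}s_{ki}v_kw_i^\top .
\]
Take $s$ uniform and put $Z:=\Pi M(X(s))-F(s)$. The operator norm of $\Pi$ is $p^{-1/2}$, which gives the bound on $\E\norm Z^2$.

Fix $k,i$ and a test $f$. If $s_{ki}\ge1$, let $s'$ be $s$ with that entry lowered by one. Then $X(s)\sim X(s')$, so for this fixed $s$,
\begin{align*}
\E[f(Z+v_kw_i^\top)\,|\,s]&=\E f\big(\Pi M(X(s))-F(s')\big)\\
&\le e^\eps\E f\big(\Pi M(X(s'))-F(s')\big)+\delta.
\end{align*}
Now average over $s$. The map $s\mapsto s'$ is injective, and $\Pb(s_{ki}=0)=1/(m+1)$.
\end{proof}

\section{A central limit theorem for step directions}\label{sec:clt}
The following theorem plays the role that the theorem of Eldan and Klartag plays in~\cite{kulkarni}. It says that no noise hides a random step better than a Gaussian scale mixture does.

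\begin{theorem}\label{thm:clt}
Let $\eps\ge0$ and $u,\eta>0$. There are integers $L$ and $B_0$ with the following property. If $B\ge B_0$ is an integer, $N=B^L$, and $Z\in\R^N$ is any random vector with $\E\norm Z^2\le uN\Lambda_N^2$, then
\[
\frac1N\sum_{k=1}^N\He(Z+v_k\|Z)\ge\bar g(u)-\eta .
\]
\end{theorem}

Only a second moment is assumed, so the independence needed for a Gaussian limit has to come from the random choice of $k$. We use two lemmas, both proved in the Appendix.

For $0\le j\le L$, let $\Ps_j$ be the partition of $[0,1)$ into half-open intervals of length $B^{-j}$. These intervals form a tree in which each $J\in\Ps_{j-1}$ has $B$ children in $\Ps_j$. Let $I_j(k)\in\Ps_j$ be the interval containing $(k-1)/N$.

The first lemma splits a step into $L$ equal contributions along one path of the tree. It is a multiscale form of the classical link between triangular matrices and the Hilbert transform, which is the source of the constant $1/\pi$; compare~\cite{mathias}.

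\begin{lemma}\label{lem:coef}
Let $B\ge2$ and $N=B^L$. There are linear functionals $c_I$ on $\R^N$, for $I\in\Ps_1\cup\dots\cup\Ps_L$, such that
\begin{align}
\sum_{j=1}^LB^{-j}\sum_{I\in\Ps_j}c_I(z)^2&\le\frac{\norm z^2}{N\Lambda_N^2}, \label{eq:ca}\\
\frac1B\sum_{I\ \mathrm{child\ of}\ J}|c_I(v_k)|&\le\frac2{\Lambda_N}, \label{eq:cb}\\
\frac1N\sum_{k=1}^N\Big|c_{I_j(k)}(v_k)-\frac1L\Big|&\le\frac2{\Lambda_N}. \label{eq:cc}
\end{align}
Here \eqref{eq:ca} holds for all $z$, \eqref{eq:cb} for all $k$ and all non-leaf $J$, and \eqref{eq:cc} for $1\le j\le L$.
\end{lemma}

The second lemma treats conditionally independent noise. It is a one-sided relative of the composition limit theorem of~\cite{drs}. We write $T+1/L$ for the vector $T$ with $1/L$ added to each coordinate.

\begin{lemma}\label{lem:indep}
For $\eps\ge0$ and $\eta>0$ there is an $L$ with the following property. If $T_1,\dots,T_L$ are conditionally independent given a random element $\rho$, and $\sum_j\E T_j^2\le u$, then
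\[
\He\big((T+1/L,\rho)\,\|\,(T,\rho)\big)\ge\bar g(u)-\eta .
\]
\end{lemma}

The coefficients of $Z$ along a path may be strongly dependent. We remove the dependence by conditioning on the empirical distribution of the coefficients below each node. By \eqref{eq:cb}, adding a step hardly changes these distributions. Nested distributions of this type are familiar from hierarchical exchangeability~\cite{ap}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Take $L$ from Lemma~\ref{lem:indep} with $\eta/2$ in place of $\eta$. Suppose the conclusion fails for vectors $Z=Z_B$ along a sequence $B\to\infty$.

\emph{Step 1: nested distributions.} Give $\bar\R=[-\infty,\infty]$ the metric $|\arctan s-\arctan t|$. Let $\Ss_L$ be a single point. Recursively, let $\Ss_{j-1}$ be the space of probability measures on $\bar\R\times\Ss_j$ with the Wasserstein-$1$ metric. Products carry the sum metric. All these spaces are compact, and none depends on $B$.

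For $z\in\R^N$ and $I\in\Ps_j$ we define $\rho_I(z)\in\Ss_j$. At a leaf it is the single point. At any other node,
\[
\rho_J(z):=\frac1B\sum_{I\ \mathrm{child\ of}\ J}\mathrm{Dirac}_{(c_I(z),\,\rho_I(z))}.
\]
Couple $\rho_J(z+v_k)$ and $\rho_J(z)$ by matching the atoms of the same child. Induction from the leaves and \eqref{eq:cb} give
\begin{equation}
\mathrm{dist}\big(\rho_J(z+v_k),\rho_J(z)\big)\le2L/\Lambda_N \label{eq:stable}
\end{equation}
for all $z,k,J$. Define
\[
W_k(z):=\Big(\big(c_{I_j(k)}(z)\big)_{j=1}^L,\ \big(\rho_{I_j(k)}(z)\big)_{j=0}^L\Big).
\]

\emph{Step 2: passing to the limit.} Let $K$ be uniform on $\{1,\dots,N\}$ and independent of $Z$. By compactness we may assume that $W_K(Z)$ converges in law to some $(T,\rho)$, where $T=(T_1,\dots,T_L)$ and $\rho=(\rho_0,\dots,\rho_L)$. By \eqref{eq:ca} and the portmanteau theorem, $\sum_j\E T_j^2\le u$. In particular $T$ is finite almost surely.

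Translation by $1/L$ is continuous on $\bar\R$. Hence linearity of the $c_I$, \eqref{eq:cc} and \eqref{eq:stable} show that $W_K(Z+v_K)$ converges in law to $(T+1/L,\rho)$. By convexity and data processing,
\[
\He\big(W_K(Z+v_K)\|W_K(Z)\big)\le\frac1N\sum_k\He(Z+v_k\|Z).
\]
The right side is below $\bar g(u)-\eta$ by assumption. Lower semicontinuity gives
\begin{equation}
\He\big((T+1/L,\rho)\,\|\,(T,\rho)\big)\le\bar g(u)-\eta. \label{eq:limit}
\end{equation}

\emph{Step 3: conditional independence.} Let $Y_{j-1}$ denote the list $(T_1,\dots,T_{j-1},\rho_0,\dots,\rho_{j-1})$. We claim that for all continuous $F$ and $h$,
\begin{equation}
\E\Big[F(Y_{j-1})\Big(h(T_j,\rho_j)-\int h\,d\rho_{j-1}\Big)\Big]=0. \label{eq:markov}
\end{equation}
The same identity holds for the coordinates of $W_K(Z)$. Indeed, $Z$ and $I_{j-1}(K)$ determine the argument of $F$, and given them $I_j(K)$ is a uniform child of $I_{j-1}(K)$. The integrand in \eqref{eq:markov} is continuous on a compact space, so the identity passes to the limit.

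Thus the conditional law of $(T_j,\rho_j)$ given $Y_{j-1}$ depends only on $\rho_{j-1}$. The law of $(T,\rho)$ therefore factors as
\[
\Pb(d\rho_0)\prod_{j=1}^L\Pb(d\rho_j\,|\,\rho_{j-1})\prod_{j=1}^L\Pb(dT_j\,|\,\rho_{j-1},\rho_j).
\]
So $T_1,\dots,T_L$ are independent given $\rho$. By Lemma~\ref{lem:indep}, the left side of \eqref{eq:limit} is at least $\bar g(u)-\eta/2$, a contradiction.
\end{proof}

\section{Main results}\label{sec:main}
We begin with the cost of linear mechanisms. Apart from the random variance, the construction is that of~\cite{fhu,huu}.

\begin{proposition}\label{prop:linear}
For $\eps\ge0$ and $\delta\in(0,1)$,
\[
J_n^*(\eps,\delta)\le u_*(\eps,\delta)\,\gamma\,(\Lambda_n+2)^2 .
\]
\end{proposition}
\begin{proof}
Let $C$ be the lower triangular Toeplitz matrix with entries $\beta_j=\binom{2j}j4^{-j}$. These are the Taylor coefficients of $(1-x)^{-1/2}$, so $C^2=A_n$. Since $\beta_j^2\le1/(\pi j)$ for $j\ge1$, every row and column of $C$ has squared norm at most $\Gamma:=\Lambda_n+2$.

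Let $u>u_*$, and choose $U\ge0$ with $\E U\le u$ and $\E g(U)\le\delta$. Let $\Sigma$ be admissible in the definition of $\gamma$, and let $G$ be an independent $n\times d$ standard Gaussian matrix. Put
\begin{equation}
M(X):=A_nX+\sqrt{U\Gamma}\;CG\,\Sigma^{1/2}. \label{eq:mech}
\end{equation}
The expected squared error at each time is at most $u\Gamma^2\tr\Sigma$.

The output is a fixed linear function of $\Gamma^{-1/2}CX\Sigma^{-1/2}+\sqrt UG$. The first term moves by at most $1$ in norm between adjacent streams. Conditioning on $U$ and using convexity gives $\He(M(X')\|M(X))\le\E g(U)\le\delta$. Now take the infimum over $u$ and $\Sigma$.
\end{proof}

\subsection{The exact constant}
To pass from scalar to vector streams we use the dual description of $\gamma$. Such dual bounds are known~\cite{enu,nt}; we include the short argument.

\begin{lemma}\label{lem:dual}
For $0<\eta<\gamma$ there are $w_1,\dots,w_r\in\Ws$ and $y_1,\dots,y_r\in\R^d$ such that $w_i^\top y_i>0$,
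\[
\sum_iy_iy_i^\top\preceq I_d\quad\mbox{and}\quad\sum_i(w_i^\top y_i)^2\ge\gamma-\eta .
\]
\end{lemma}
\begin{proof}
Let $\alpha>0$. Let $S$ maximize $\tr(S+\alpha I_d)^{1/2}$ over the closed convex hull of $\{ww^\top:w\in\Ws\}$, and put $R=(S+\alpha I_d)^{1/2}$. The first order condition gives, for $w\in\Ws$,
\[
w^\top R^{-1}w\le\tr(R^{-1}S)\le\tr R.
\]
So $\Sigma=(\tr R)R$ is admissible, and $\sqrt\gamma\le\tr R\le\tr S^{1/2}+d\sqrt\alpha$.

Taking $\alpha$ small and approximating, we find a finite convex combination $S=\sum_ip_iw_iw_i^\top$ with $(\tr S^{1/2})^2\ge\gamma-\eta$. Put $y_i=\sqrt{p_i}\,S^{-1/2}w_i$, using the pseudoinverse. Then $\sum_iy_iy_i^\top$ is an orthogonal projection. By Jensen's inequality,
\[
\sum_i(w_i^\top y_i)^2=\sum_ip_i(w_i^\top S^{-1/2}w_i)^2\ge(\tr S^{1/2})^2 .
\]
Finally, discard the indices with $w_i^\top y_i=0$.
\end{proof}

We can now show that \eqref{eq:mech} is asymptotically optimal.

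\begin{theorem}\label{thm:main}
Fix the alphabet, $\eps\ge0$ and $\delta\in(0,1)$. Then
\[
\lim_{n\to\infty}\frac{J_n^*(\eps,\delta)}{(\ln n/\pi)^2}=\gamma\,u_*(\eps,\delta).
\]
For continual counting with $\eps\le1$ and $\delta\le1/2$, the limit is $\sigma^2(\eps,\delta)$.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:linear} gives the upper bound. For the lower bound fix $0<u<u_*$, and take $0<\eta<\gamma$ so small that $\delta+2\eta<\bar g(u)$. Take $w_i,y_i$ from Lemma~\ref{lem:dual} and $L,B_0$ from Theorem~\ref{thm:clt}. Choose integers $m\ge1/\eta$ and $p\ge rm/\eta$. None of these choices depends on $n$. Put
\[
B=\big\lfloor(n/(rm+p))^{1/L}\big\rfloor,\qquad N=B^L .
\]
As $n\to\infty$ we have $N(rm+p)/n\to1$ and $\Lambda_N/\Lambda_n\to1$.

Let $n$ be so large that $B\ge B_0$. Let $M$ be $(\eps,\delta)$-private and take $Z$ from Lemma~\ref{lem:reduce}. Put $Z_i:=Zy_i/(w_i^\top y_i)\in\R^N$. Adding $v_kw_i^\top$ to $Z$ adds $v_k$ to $Z_i$. So for every $k$,
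\[
\He(Z_i+v_k\|Z_i)\le\delta+\eta<\bar g(u)-\eta .
\]
Theorem~\ref{thm:clt} now forces $\E\norm{Z_i}^2>uN\Lambda_N^2$. Hence
\[
\frac{nJ(M)}p\ge\E\norm Z^2\ge\sum_i\E\norm{Zy_i}^2\ge(\gamma-\eta)uN\Lambda_N^2 .
\]
It follows that $\liminf_nJ_n^*/\Lambda_n^2\ge(\gamma-\eta)u/(1+\eta)$. Let $\eta\to0$ and then $u\to u_*$. The last assertion follows from Lemma~\ref{lem:g}.
\end{proof}

\subsection{An explicit bound, and pure privacy}
Theorem~\ref{thm:main} keeps $\delta$ fixed. When $\delta$ is very small, the events that reveal an entry are too rare for a limit in law to detect. We again look at the noise from a random step, but now estimate exponential moments directly.

As in~\cite{bl}, evidence is accumulated along a path in a tree. The difficulty specific to mean squared error is that a mechanism can afford very large noise on a small set of paths. Our test rewards evidence at rate $\lambda$ and penalizes large noise at rate $\lambda^2$. This penalty suppresses the noisy paths, yet is too small to cancel the effect of the step. The proof is in the Appendix.

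\begin{proposition}\label{prop:explicit}
Let $N=2^{L+2}$, $0<\eps\le1$ and $4\le q\le L/1280^2$. If a random vector $Z\in\R^N$ satisfies
\[
\frac1N\sum_{k=1}^N\He(Z+v_k\|Z)\le\eps e^{-6q},
\]
then $\E\norm Z^2\ge NqL^2/(10240\,\eps)^2$.
\end{proposition}

\begin{theorem}\label{thm:order}
There are absolute constants $c_0,c_1,c_2,n_0>0$ such that for continual counting with $n\ge n_0$, $n^{-1/4}\le\eps\le1$ and $0\le\delta\le c_0\eps$,
\[
c_1\le\frac{\eps^2\,J_n^*(\eps,\delta)}{\ln^2n\cdot\min\{\ln n,\ \ln(\eps/\delta)\}}\le c_2 .
\]
In particular, $J_n^*(\eps,0)=\Theta(\eps^{-2}\ln^3n)$.
\end{theorem}
\begin{proof}
\emph{Upper bound.} The binary tree mechanism~\cite{dnpr,css} is $(\eps,0)$-private and has cost $O(\eps^{-2}\ln^3n)$. For $\delta>0$, \eqref{eq:gprime} and $\eps\le1$ give
\[
g(\mu^{-2})=\int_0^\mu\varphi\Big(\frac t2-\frac\eps t\Big)dt\le\mu\,e^{-\eps^2/(2\mu^2)} .
\]
Take $\mu=\eps/\sqrt{2\ln(\eps/\delta)}$. If $c_0\le1/2$, then $\mu\le\eps$ and the right side is at most $\delta$. Thus $u_*\le\sigma^2\le2\eps^{-2}\ln(\eps/\delta)$, and Proposition~\ref{prop:linear} applies.

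\emph{Lower bound.} Apply Lemma~\ref{lem:reduce} with $r=1$, $w_1=1$ and $m=p=\lceil\sqrt n\rceil$. Let $N=2^{L+2}$ be the largest power of two with $2mN\le n$. Then $L$ has order $\ln n$ and $\E\norm Z^2\le4NJ(M)$. Moreover $\He(Z+v_k\|Z)\le\delta':=\delta+n^{-1/2}$ for all $k$, and
\[
\delta'/\eps\le2\max\{\delta/\eps,\ n^{-1/4}\}.
\]
Put $q=\min\{\frac16\ln(\eps/\delta'),\ L/1280^2\}$. For small $c_0$ and large $n_0$ we have $q\ge4$, and $q$ is at least a constant multiple of $\min\{\ln n,\ln(\eps/\delta)\}$. Proposition~\ref{prop:explicit} gives $4J(M)\ge qL^2/(10240\,\eps)^2$.
\end{proof}

\begin{remark}
The mechanisms in both upper bounds run online, and their guarantees hold at each time separately. Theorems~\ref{thm:main} and~\ref{thm:order} therefore remain true if mechanisms must be online, or if the cost is the largest expected squared error over time.
\end{remark}

\section{Conclusion}\label{sec:conc}
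We showed that linear mechanisms with Gaussian noise attain the optimal leading constant for private running sums, once a random variance is allowed. In the usual range of parameters a fixed variance suffices. As for static teams, the reason is that high-dimensional noise behaves in a Gaussian way when seen from a random direction. We also found the order of the optimal error for small $\delta$, which shows that pure privacy costs a factor of order $\ln n$ in mean squared error. Our proof gives no rate of convergence in Theorem~\ref{thm:main}, and the leading constant for $\delta=0$ remains open.

\appendices

\section{Proof of Lemma~\ref{lem:g}}
The function $\bar g$ is nonincreasing, and it is convex because laws of $U$ can be mixed. By Markov's inequality, $g(2u)/2\le\bar g(u)\le g(u)$ and $\bar g(u)\ge(1-\sqrt u)\,g(\sqrt u)$. So $\bar g$ is positive and continuous, equals $1$ at $0$, and tends to $0$. A convex function with these properties is strictly decreasing.

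By \eqref{eq:gprime}, $g''(u)$ has the sign of $4\eps^2u^2+12u-1$. Hence $g$ is concave on $[0,u_0]$ and convex on $[u_0,\infty)$ for some $u_0\le1/12$.

Suppose $\delta\le1/2$ and $\sigma^2\ge1/(2\pi)$, and let $\ell$ be the tangent to $g$ at $\sigma^2$. Since $\sigma^2>u_0$, we have $\ell\le g$ on $[u_0,\infty)$. Also
\[
\ell(0)\le\delta+\frac1{2\sigma\sqrt{2\pi}}\le1=g(0),
\]
so concavity gives $\ell\le g$ on $[0,u_0]$. Therefore $\E g(U)\ge\ell(\E U)\ge\delta$ whenever $\E U\le\sigma^2$. This proves $\bar g(\sigma^2)=\delta$.

Finally, $g$ is nonincreasing in $\eps$. For $\eps\le1$ this gives $g(1/4)\ge\Phi(1/2)-e\,\Phi(-3/2)>1/2$, so $\sigma^2>1/4$ when $\delta\le1/2$. For any fixed $\eps$, $\sigma^2\to\infty$ as $\delta\to0$. \qed

\section{Proof of Lemma~\ref{lem:coef}}
Write $\Lambda=\Lambda_N$. Associate with $z\in\R^N$ the function $\zeta$ that equals $z_t/\Lambda$ on $[(t-1)/N,t/N)$ and vanishes outside $[0,1)$. Then $\int\zeta^2=\norm z^2/(N\Lambda^2)$.

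Put $a_j=B^{-j}$ and $b_j=B^{1-j}$, and define
\begin{align*}
\kappa_j(t)&:=\frac1\pi\Big(\frac t{t^2+a_j^2}-\frac t{t^2+b_j^2}\Big),\\
\zeta_j(x)&:=\int\kappa_j(t-x)\zeta(t)\,dt .
\end{align*}
For $I\in\Ps_j$, let $c_I(z)$ be the average of $\zeta_j$ over $I$.

The kernel $\kappa_j$ is a difference of two conjugate Poisson kernels. Its Fourier transform has modulus $e^{-a_j|\omega|}-e^{-b_j|\omega|}$. These numbers are nonnegative, and their sum over $j$ telescopes to at most $1$. So the sum of their squares is at most $1$, and Plancherel's theorem gives $\sum_j\int\zeta_j^2\le\int\zeta^2$. Jensen's inequality on each interval yields \eqref{eq:ca}.

Now let $z=v_k$ and $s=(k-1)/N$, so that $\zeta=\Lambda^{-1}1_{[s,1)}$. Integration gives
\[
\zeta_j(x)=\frac{D_j(x-s)-D_j(x-1)}\Lambda,
\]
where
\[
D_j(x):=\frac1{2\pi}\ln\frac{x^2+b_j^2}{x^2+a_j^2}\ge0,\qquad\int_\R D_j=b_j-a_j .
\]
A node $J\in\Ps_{j-1}$ has length $b_j$. The left side of \eqref{eq:cb} is therefore at most $b_j^{-1}\int|\zeta_j|\le2/\Lambda$.

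For $x\in I_j(k)$ we have $|x-s|\le a_j$. Since $D_j(0)=(\ln B)/\pi=\Lambda/L$, this gives
\[
\frac\Lambda L-\frac{\ln2}{2\pi}\le D_j(x-s)\le\frac\Lambda L .
\]
Averaging $D_j(x-1)$ over $x\in I_j(k)$ and then over $k$ gives $\int_0^1D_j(x-1)\,dx\le1$. These two estimates prove \eqref{eq:cc}. \qed

\section{Proof of Lemma~\ref{lem:indep}}
Let $V:=\sum_j\E[T_j^2\,|\,\rho]$, so that $\E V\le u$. It suffices to find a test $f$ such that, almost surely,
\begin{equation}
\E\big[f(T+1/L,\rho)-e^\eps f(T,\rho)\,\big|\,\rho\big]\ge g(V)-\eta, \label{eq:goal}
\end{equation}
because $\E g(V)\ge\bar g(u)$.

Choose $V_0$ with $g(V_0)\le\eta$, and set $f=0$ when $V>V_0$. By uniform continuity, choose $\alpha>0$ with $g(x+\alpha)\ge g(x)-\eta/2$ for all $x\ge0$. From now on we condition on $\rho$ and assume $V\le V_0$.

Let $L\ge3$ and $\tau=L^{-1/4}$, so that $1/L\le\tau/2$. Let $\psi$ be truncation to $[-\tau,\tau]$. The variance of $\sum_j\psi(T_j)$ is at most $V$. Add an independent centred Gaussian variable $G$ so that
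\[
S:=G+\sum_j\big(\psi(T_j)-\E\psi(T_j)\big)
\]
has variance exactly $w:=V+\alpha$. Let $S'$ be the same expression with $\psi(T_j+1/L)$ in place of $\psi(T_j)$, keeping $G$ and the centring constants unchanged.

The centred summands are bounded by $2\tau$. Apply the Berry--Esseen inequality for independent summands, which holds with constant $1$, treating $G$ as a sum of arbitrarily small Gaussian terms. We get
\[
\sup_x\big|\Pb(S\le x)-\Phi(x/\sqrt w)\big|\le\frac{2\tau V}{w^{3/2}}\le\frac{2\tau}{\sqrt\alpha}.
\]
Each difference $\psi(T_j+1/L)-\psi(T_j)$ lies in $[0,1/L]$, and it equals $1/L$ when $|T_j|\le\tau/2$. Hence $1-(S'-S)$ is nonnegative, with mean at most $4V/(L\tau^2)=4V\tau^2$. By Markov's inequality,
\[
\Pb(S'-S<1-\tau)\le4V_0\tau .
\]
With $a:=\eps w+1/2$, these estimates give
\begin{align*}
\Pb(S>a)&\le\Phi\Big(\frac{-a}{\sqrt w}\Big)+\frac{2\tau}{\sqrt\alpha},\\
\Pb(S'>a)&\ge\Phi\Big(\frac{1-a}{\sqrt w}\Big)-\frac{3\tau}{\sqrt\alpha}-4V_0\tau .
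\end{align*}
By the definition of $g$,
\[
\Pb(S'>a)-e^\eps\Pb(S>a)\ge g(w)-\Big(\frac{3+2e^\eps}{\sqrt\alpha}+4V_0\Big)\tau .
\]
The right side is at least $g(V)-\eta$ once $L$ is large in terms of $\eps$ and $\eta$.

Let $f$ be the indicator of $\{S>a\}$, viewed as a function of $T$ and averaged over $G$. It depends on $\rho$ only through conditional moments, so it is measurable. It satisfies \eqref{eq:goal}. \qed

\section{Proof of Proposition~\ref{prop:explicit}}
Put $\lambda:=\sqrt{q/L}\le1/1280$ and $\theta:=\lambda L/(256\eps)$. Since $\lambda L=q/\lambda$, we have $\theta\ge20$. Suppose the conclusion fails. This means that
\begin{equation}
\E\norm Z^2/N<L(\theta/40)^2. \label{eq:contra}
\end{equation}

\emph{Step 1: coefficients along a path.} Write $k-1$ with $L+2$ binary digits, the most significant first. Let $r_j(k)$ be $1$ if digit $j$ is zero, and $-1$ otherwise. For $1\le j\le L$, let $I$ be the interval of indices that share their first $j-1$ digits with $k$. Let $h_I$ take the values $-1,1,1,-1$ on the four quarters of $I$ and vanish elsewhere. Define
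\[
T_j(z,k):=r_j(k)\,h_I^\top z/|I| .
\]
Let $K$ be uniform and independent of $Z$, and write $T_j=T_j(Z,K)$.

Each $h_I$ is the difference of the Haar functions of the two halves of $I$. So the $h_I$ are mutually orthogonal, and $\norm{h_I}^2=|I|$. Bessel's inequality gives $\sum_j\E T_j^2\le\E\norm Z^2/N$. By \eqref{eq:contra} and the Cauchy--Schwarz inequality,
\begin{equation}
\sum_j\E|T_j|\le L\theta/40. \label{eq:l1}
\end{equation}

Adding $v_K$ to $Z$ adds $\Delta_j:=T_j(v_K,K)$ to $T_j$. Suppose $|I|=4b$ and exactly $i$ indices precede $K$ in its half of $I$. Direct summation gives
\[
\Delta_j=\frac{\min\{i,\,2b-i\}}{4b}\in[0,1/4].
\]
In particular $\Delta_j\ge1/8$ when $r_{j+1}(K)\ne r_{j+2}(K)$. Let $Q$ be the number of $j\in\{1,\dots,L\}$ for which these two signs differ. It is binomial with parameters $L$ and $1/2$, so $\Pb(Q<L/4)\le e^{-L/8}$ by Hoeffding's inequality.

\emph{Step 2: the statistic.} Let $\psi(t)$ be $t/\theta$ truncated to $[-1,1]$, and let $\chi(t):=\min\{1,2|t|/\theta\}$. Put
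\begin{gather*}
S:=\sum_j\psi(T_j),\qquad R:=\sum_j\chi(T_j),\\
F:=\lambda S-20\lambda^2R .
\end{gather*}
Let $F'$ be the value of $F$ when $Z$ is replaced by $Z+v_K$.

Under this replacement $S$ cannot decrease. Since $\chi$ is $(2/\theta)$-Lipschitz, $20\lambda^2R$ increases by at most $10\lambda^2L/\theta=2560\lambda\eps\le2\eps$. So $F'\ge F-2\eps$ always.

Consider the event
\[
\Gs:=\{Q\ge L/4,\ R\le L/8,\ F\le4q\}.
\]
On $\Gs$, at least $L/8$ indices satisfy both $\Delta_j\ge1/8$ and $|T_j|<\theta/2$. For each of them, $\psi(T_j)$ increases by at least $1/(8\theta)$. Thus $\lambda S$ increases by at least $\lambda L/(64\theta)=4\eps$. Hence $F'\ge F+2\eps$ on $\Gs$.

\emph{Step 3: exponential moments.} Given $Z$ and the first $j-1$ digits of $K$, the variable $\psi(T_j)$ is symmetric and bounded by $1$. So $\E S=0$ and $\E e^{tS}\le e^{t^2L/2}$ for all real $t$. By \eqref{eq:l1}, $\E R\le L/20$. Jensen's inequality gives
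\[
\E e^F\ge e^{\E F}\ge e^{-q}.
\]
Also $\E e^{2F}\le\E e^{2\lambda S}\le e^{2q}$. For the three ways in which $\Gs$ can fail, we obtain
\begin{align*}
\E[e^F;\,Q<L/4]&\le e^{q-L/16}\le e^{-2q},\\
\E[e^F;\,R>L/8]&\le e^{-5q/2}\,\E e^{\lambda S}\le e^{-2q},\\
\E[e^F;\,F>4q]&\le e^{-4q}\,\E e^{2F}\le e^{-2q}.
\end{align*}
The first line uses the Cauchy--Schwarz inequality. So $\E[e^F;\Gs^c]\le3e^{-2q}$.

\emph{Step 4: the test.} Let $f(x):=\min\{1,e^{x-4q-2\eps}\}$. On $\Gs$ we have $f(F)=e^{F-4q-2\eps}$ and
\[
f(F')-e^\eps f(F)\ge(e^{2\eps}-e^\eps)f(F)\ge\eps f(F).
\]
Off $\Gs$ we have $f(F)\le e^{F-4q-2\eps}$ and
\[
f(F')-e^\eps f(F)\ge(e^{-2\eps}-e^\eps)f(F)\ge-4\eps f(F).
\]
For each fixed value of $K$, $f(F)$ is a test applied to $Z$. Therefore
\begin{align*}
&\frac1N\sum_k\He(Z+v_k\|Z)\\
&\qquad\ge\eps e^{-4q-2\eps}\big(\E e^F-5\,\E[e^F;\Gs^c]\big)\\
&\qquad\ge\eps e^{-5q-2}(1-15e^{-q})>\eps e^{-6q},
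\end{align*}
where we used $q\ge4$. This contradicts the hypothesis. \qed

\end{document}
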